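\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Cb}{{\bf C}}
\newcommand{\Eb}{{\bf E}}
\newcommand{\Nb}{{\bf N}}
\newcommand{\Zb}{{\bf Z}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Qc}{{\mathcal Q}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Perfect von Neumann algebras]
{Von Neumann algebras with an almost periodic state are perfect}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a von Neumann algebra with separable predual is perfect if it has a faithful normal almost periodic state. This confirms a conjecture of Akemann, Anderson, and Pedersen for all separably acting semifinite algebras and all separably acting factors not of type ${\rm III}_1$.
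\end{abstract}

\maketitle

Let $M$ be a unital C*-algebra and let $P(M)$ be its set of pure states, with the weak* topology. Represent $M$ on $\bigoplus H_\pi$, using one irreducible representation from each class, so that every pure state extends normally to $\prod \Bc(H_\pi)$. Let $M_c$ consist of those $y \in \prod \Bc(H_\pi)$ for which $f(y)$, $f(y^*y)$, and $f(yy^*)$ are continuous functions of $f \in P(M)$. Akemann and Shultz \cite{AS} showed that $M_c$ is a C*-algebra, and they called $M$ {\it perfect} if $M_c = M$. Akemann, Anderson, and Pedersen \cite{AAP} conjectured in 1986 that every von Neumann algebra is perfect; see also \cite{W}.

The question comes from the noncommutative Stone-Weierstrass problem. Shultz \cite{Sh}, building on Glimm's theorem \cite{G}, proved that one always recovers $M$ if the three functions are required to be {\it uniformly} continuous. Continuity alone is not enough in general: the CAR algebra is not perfect. As evidence for their conjecture, Akemann, Anderson, and Pedersen showed that under the continuum hypothesis a separably acting von Neumann algebra has only trivial diffuse sequences, a property which characterizes perfection among separable C*-algebras. Injective von Neumann algebras are easily seen to be perfect, but we know of no earlier proof for any noninjective factor.

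We prove the conjecture, with no extra set-theoretic hypothesis, for von Neumann algebras with separable predual which have a faithful normal almost periodic state. Among algebras with separable predual, this covers all semifinite algebras, all factors of type ${\rm III}_\lambda$ with $0 \leq \lambda < 1$, and many factors of type ${\rm III}_1$. Assuming the continuum hypothesis, we also prove it for ${\rm II}_1$ factors of cardinality $2^{\aleph_0}$, such as ultrapowers. We do not prove the conjecture in full. The separably acting factors which remain are the noninjective ones of type ${\rm III}_1$ that have no almost periodic state.

The method is adapted from Akemann and Weaver \cite{AW}. They build a pure state by dealing with one operator at a time, using an excising projection of Anderson \cite{A0}, and at each step they retain the freedom to give the state a prescribed defect. Their defect is failure to be pure on a masa. Ours is failure to have a unique extension to $M_c$. The work lies in showing that this defect survives an excision. For that we multiply random unitaries taken from two masas and follow the product forward and backward in time, an idea suggested by the fact that two elliptic isometries of a tree with no common fixed point have a hyperbolic product \cite{Se}. The use of masas and conditional expectations in Stone-Weierstrass problems goes back to Sakai \cite{Sa} and Anderson and Bunce \cite{AB}.

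\medskip

Call a unital inclusion of C*-algebras $M \subseteq A$ {\it tight} if every pure state of $M$ has a unique extension to a state of $A$, and $M$ acts irreducibly in the GNS representation of that extension. Tightness passes to the corners $qMq \subseteq qAq$, for projections $q \in M$.

The inclusion $M \subseteq M_c$ is tight. Indeed, let $\psi$ be a state of $M_c$ which extends $f \in P(M)$. It is a weak* limit of averages of pure states of $M$ with respect to finitely supported probability measures. Since $f$ is an extreme point, these measures converge to the point mass at $f$, so $\psi(y) = f(y)$ for $y \in M_c$ by continuity. Irreducibility is clear. Consequently, if $E: M_c \to M$ is a conditional expectation, then $f(E(y)) = f(y)$ for all $f \in P(M)$, and so $y = E(y) \in M$. Thus it suffices to find conditional expectations for tight inclusions.

From now on $M$ is a von Neumann algebra, $M \subseteq A$ is tight, and $\phi$ is a faithful normal almost periodic state on $M$. An {\it eigenoperator} is an element $x \in M$ such that, for some $c > 0$, we have $\phi(xm) = c\phi(mx)$ for all $m \in M$. Almost periodicity means that the eigenoperators span a weak* dense subspace \cite{C2}. Let $N$ be the centralizer of $\phi$, with trace $\tau = \phi|_N$, trace norm $\|x\|_2 = \tau(x^*x)^{1/2}$, and center $Z$. If $x = v|x|$ is an eigenoperator, then $|x| \in N$, $vNv^* \subseteq N$, and $v$ is an eigenoperator with the same constant. We write $E_D$ for the $\phi$-preserving conditional expectation of $M$ onto a von Neumann subalgebra $D$ of $N$. A {\it partition} is a finite family of projections in $N$ with sum $1$.

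Every masa $D$ of $N$ is a masa of $M$. For $D' \cap M$ is invariant under the modular group, so it is generated by the partial isometries $v$ in it which are eigenoperators. The projections $v^*v$ and $vv^*$ lie in $D' \cap N = D$, so they commute with $v$ and are therefore equal. If $v \neq 0$ this forces $c = 1$, and hence $v \in D$.

The first lemma is the analog of Anderson's theorem \cite{A1} for atomic masas. Its proof is a measurable form of the maximal cut argument used for paving in \cite{BHKW}. We need Ekeland's principle \cite{E}: if $F$ is continuous and bounded below on a complete metric space and $\epsilon > 0$, then there is a point $e$ such that $F(e') \geq F(e) - \epsilon d(e,e')$ for all $e'$.

\begin{lemma}\label{PURE}
If $D$ is a masa of $N$ and $\chi$ is a character of $D$, then $\chi \circ E_D$ is a pure state on $M$.
\end{lemma}

\begin{proof}
Fix $a \in M$ with $\|a\| \leq 1$ and $E_D(a) = 0$, and define $\Theta(d) = E_D(a^*da)$ for $d \in D$. Then $\mu = \sum_{k \geq 0} 2^{-k}\tau \circ \Theta^k$ is a faithful normal positive functional on $D$, and $\mu \circ \Theta \leq 2\mu$. For projections $p,q \in D$ set
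$$\nu(p,q) = \mu(q\Theta(p)) + \mu(p\Theta(q)).$$
This is symmetric and additive in each variable, and $\nu(p,1) \leq 3\mu(p)$. Hence $\nu(p,q) = \mu(ph_q)$, where $h_q \in D$ is additive in $q$ and $\Theta(q) \leq h_q \leq 3$.

Fix $m \in \Nb$ and $\epsilon > 0$. Apply Ekeland's principle to the function $\sum \nu(e_i,e_i)$ on the space of partitions $(e_1, \ldots, e_m)$ in $D$, with the metric $\sum \mu(|e_i - e_i'|)$. We claim that the resulting partition satisfies $e_ih_{e_i} \leq 3/m + 2\epsilon$ for all $i$. Otherwise, since $\sum_j h_{e_j} \leq 3$, there are $j \neq i$ and a nonzero projection $p \leq e_i$ in $D$ on which $h_{e_i} \geq 3/m + 2\epsilon$ and $h_{e_j} \leq 3/m$. As $(p_s)$ runs through the finite decompositions of $p$ in $D$, the net $\sum p_sap_s$ converges in $L^2(M, \mu \circ E_D)$ to $pE_D(a) = 0$, because $D$ is a masa of $M$. That is, $\sum \nu(p_s,p_s) \to 0$. So after shrinking $p$ we may assume $\nu(p,p) < \epsilon\mu(p)$. Moving $p$ from $e_i$ to $e_j$ now changes the function by
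$$2\nu(p,e_j) - 2\nu(p,e_i) + 2\nu(p,p) < -2\epsilon\mu(p),$$
while the distance moved is $2\mu(p)$. This contradiction proves the claim.

Let $f = \chi \circ E_D$. The index $i$ with $\chi(e_i) = 1$ satisfies $f(a^*e_ia) \leq 3/m + 2\epsilon$. In the GNS representation of $f$, with cyclic vector $\xi$, the projections $e \in D$ with $\chi(e) = 1$ decrease to a projection $\Pi$ which fixes $\xi$, and we have just shown that $\Pi a\xi = 0$ whenever $E_D(a) = 0$. Also $d\xi = \chi(d)\xi$ for $d \in D$. So $\Pi$ is the projection onto $\Cb\xi$. It lies in the weak closure of $M$, and hence the representation is irreducible.
\end{proof}

Let $\Omega$ be the compact convex set of states on $A$ which extend $\phi$. For $X \subseteq N$, say that $\psi \in \Omega$ is {\it $X$-central} if $\psi(xy) = \psi(yx)$ for all $x \in X$ and $y \in A$. Both sides are bounded by $\|x\|_2\|y\|$, so such a state is central for the von Neumann algebra generated by $X$ whenever $X$ is self-adjoint.

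For each masa $D$ of $N$ there is exactly one $D$-central state $\psi_D \in \Omega$. It exists by the Markov-Kakutani theorem. For uniqueness, note that any $D$-central $\psi \in \Omega$ defines a conditional expectation $E: A \to D$ extending $E_D$, by the formula $\tau(E(y)d) = \psi(yd)$. By Lemma \ref{PURE} and tightness, $\chi \circ E$ is independent of $\psi$ for every character $\chi$. Therefore so is $\psi = \tau \circ E$.

Uniqueness has three consequences. First, $\psi_{wDw^*}(y) = \psi_D(w^*yw)$ for unitaries $w \in N$. Second, for a projection $q \in D$ the restriction of $\psi_D$ to $qAq$ depends only on $Dq$. Third, by compactness, for each $y \in A$ and $\epsilon > 0$ there is a partition $\Pc \subseteq D$ such that
\begin{equation}\label{FINE}
|\psi(y) - \psi_D(y)| < \epsilon \qquad \mbox{for every $\Pc$-central $\psi \in \Omega$.}
\end{equation}

Fix a self-adjoint $b \in A$ with $\|b\| \leq 1$. For a projection $q \in N$ define
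$$\osc(q) = \sup\, \big(\psi_D(qbq) - \psi_{D'}(qbq)\big),$$
where $D$ and $D'$ range over the masas of $N$ which contain $q$. Then $0 \leq \osc(q) \leq 2\tau(q)$, and $\osc(q)/\tau(q)$ is the value of $\osc(1)$ for the corner $qMq \subseteq qAq$ and the element $qbq$. For any partition $\Qc$ we have
\begin{equation}\label{ADD}
\sum_{q \in \Qc} \osc(q) = \sup_{D, D' \supseteq \Qc} \big(\psi_D(b) - \psi_{D'}(b)\big).
\end{equation}
The next lemma is a version of Connes' hypertrace argument \cite{C3}.

\begin{lemma}\label{EXP}
If $\osc(1) = 0$ for every choice of $b$, then there is a conditional expectation of $A$ onto $M$.
\end{lemma}

\begin{proof}
The hypothesis says that all the states $\psi_D$ equal a single state $\psi$, which is therefore $N$-central. Let $x = v|x|$ be an eigenoperator with constant $c$, and put $e = v^*v$. The functional
$$y \mapsto c^{-1}\psi(vyv^*) + \psi((1-e)y(1-e))$$
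belongs to $\Omega$ and is central for any masa of $N$ which contains $e$, so it equals $\psi$. Thus $\psi(vyv^*) = c\psi(eye)$. Using $N$-centrality we get
$$\psi(vy) = \psi(v(yv)v^*) = c\psi(yv),$$
and then $\psi(xy) = c\psi(yx)$, for all $y \in A$.

Let $\xi$ be the cyclic vector in $L^2(M,\phi)$ and define a unital completely positive map $T: A \to \Bc(L^2(M,\phi))$ by $\langle T(y)m\xi, m'\xi\rangle = \psi(m'^*ym)$. It is the identity on $M$. For eigenoperators $x$, the maps $R_x: m\xi \mapsto mx\xi$ are bounded and generate the commutant of $M$. The identity just proved gives
$$\langle T(y)R_xm\xi, m'\xi\rangle = c^{-1}\langle T(y)m\xi, R_{x^*}m'\xi\rangle.$$
Taking $y = 1$ shows that $R_x^* = c^{-1}R_{x^*}$, so every $T(y)$ commutes with $R_x$. Hence $T(A) = M$.
\end{proof}

Given $\eta > 0$, call a projection $p \in N$ {\it $\eta$-good} if there is an element $a \in M$ such that
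$$\psi(x^*p|b-a|^2px) \leq \eta^2\|px\|_2^2 \qquad \mbox{for all $x \in N$ and $\psi \in \Omega$.}$$

\begin{lemma}\label{GOOD}
Every projection in $N$ is a countable orthogonal sum of $\eta$-good projections.
\end{lemma}

\begin{proof}
By maximality it suffices to find a nonzero $\eta$-good projection below a given nonzero projection $q \in N$. Choose a masa $D$ of $N$ containing $q$ and a character $\chi$ of $D$ with $\chi(q) = 1$. Let $f$ denote the pure state $\chi \circ E_D$ and also its extension to $A$. By tightness and Kadison's transitivity theorem there is an $a \in M$ with $f(|b-a|^2) = 0$. Since the extension is unique, the Hahn-Banach theorem provides $m \in M$ with $m \geq |b-a|^2$ and $f(m) < \eta^2$. So there is a nonzero projection $p' \leq q$ in $D$ with $\tau(p'E_N(m)p') < \eta^2\tau(p')$. The spectral projection $p \in p'Np'$ of $p'E_N(m)p'$ for the interval $[0,\eta^2]$ is then nonzero, and
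$$\psi(x^*p|b-a|^2px) \leq \tau(x^*pE_N(m)px) \leq \eta^2\|px\|_2^2. \qedhere$$
\end{proof}

For the next two lemmas suppose $N$ is of type ${\rm II}_1$. Let $N^\Uc$ be its tracial ultrapower with respect to a free ultrafilter $\Uc$ over $\Nb$, and write $E_Z$ also for the center-valued trace on $N^\Uc$. Let $B$ be a separable unital C*-subalgebra of $N$ with $E_Z(B) \subseteq B$. A {\it reduced word} of length $n \geq 1$ in a unitary $g$ is a product
$$x_0g^{\epsilon_1}x_1 \cdots g^{\epsilon_n}x_n \qquad (\epsilon_k = \pm 1)$$
whose coefficients satisfy $E_Z(x_k) = 0$ whenever $0 < k < n$ and $\epsilon_k \neq \epsilon_{k+1}$. We say that $g \in N^\Uc$ is {\it free from $B$} if $E_Z$ vanishes on all reduced words in $g$ with coefficients in $B$. Equivalently, $g$ is a Haar unitary which is free from $B$ with amalgamation over the center. If $g$ is free from $B$, then so are $g^*$ and $ygy'$, for any unitaries $y,y' \in B$.

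Such unitaries exist by the following theorem of Popa \cite{P}. Let $Q$ be a von Neumann subalgebra of a ${\rm II}_1$ factor $R$, no corner of which embeds into $Q' \cap R$ inside $R$, and let $X$ be a separable subspace of $R^\Uc$ orthogonal to $(Q' \cap R)^\Uc$. Then $Q^\Uc$ contains a diffuse abelian subalgebra which is free independent from $X$ relative to $(Q' \cap R)^\Uc$. We apply this with $Q = N$ and $R = N * L(\Zb)$, so that $Q' \cap R = Z$.

We will use one computation. Suppose $g$ is free from $B$, and $y$ is a reduced word in $g$ with coefficients in the unit ball of $B$ and $x_0 = x_n = 1$. Splitting each coefficient into its central and centered parts writes $y$ as a $Z$-linear combination of alternating centered words which begin and end with nonzero powers of $g$. So for projections $p,p' \in B$, freeness gives
\begin{equation}\label{FREE}
E_Z(|pyp'|^2) = E_Z(p)E_Z(|y|^2)E_Z(p') \leq E_Z(p)E_Z(p').
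\end{equation}

If $\psi \in \Omega$ has GNS space $H$ and cyclic vector $\xi$, we let $A$ act diagonally on the ultrapower $H^\Uc$. Each $x = (x_n) \in N^\Uc$ defines a vector $x\xi = (x_n\xi)$ of norm $\|x\|_2$.

\begin{lemma}\label{RAND}
Let $p_0, \ldots, p_m \in B$ be a partition such that $\tau(p_0) \leq \eta^2$ and each $p_i$, $i \geq 1$, is $\eta$-good with witness $a_i$. Put $a = \sum_{i \geq 1} a_ip_i$. Let $g$ be free from $B$, let $z = \sum_{i \geq 0} \lambda_ip_i$ where the $\lambda_i$ are independent and uniformly distributed on the unit circle, and put $u = zg$. Let
$$W = ux_1u^{\epsilon_2}x_2 \cdots u^{\epsilon_n}x_n$$
be a reduced word whose coefficients are fixed contractions in $B$ which commute with all the $p_i$. Then for every $Z$-central $\psi \in \Omega$,
$$\Eb\|(b-a)W\xi\| \leq (2n+2)\eta.$$
\end{lemma}

\begin{proof}
Substitute $u = zg$ and replace each $z^*x_kz$ that appears by $x_k$. This gives $W = zY$, where
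$$Y = gy_1g^{\epsilon_2}y_2 \cdots g^{\epsilon_n}y_n$$
and each $y_k$ is $x_k$, $x_kz$, or $z^*x_k$. Moreover $y_k = x_k$ whenever $k < n$ and $\epsilon_k \neq \epsilon_{k+1}$. So $Y$ is a reduced word in $g$, and it stays reduced if the occurrences of $z$ in it are replaced by other elements of $B$. For $i,j \geq 1$ let $Y_i$ be the result of setting $\lambda_i = 0$ in $Y$, and let $Y_{ij}$ be the result of setting $\lambda_i = \lambda_j = 0$. These are contractions. By telescoping, $Y - Y_i$ is a sum of at most $n$ terms $yp_iy'$, with $y$ as in (\ref{FREE}) and $\|y'\| \leq 1$. The same holds for $Y_i - Y_{ij}$, with $p_j$ in place of $p_i$. Writing $t_i = E_Z(p_i)$, we obtain
\begin{equation}\label{DIFF}
\|tp_i(Y - Y_i)\|_2 \leq n\|tt_i\|_2, \qquad
\|p_i(Y_i - Y_{ij})\|_2 \leq n\tau(t_it_j)^{1/2}
\end{equation}
for all $t \in Z$ and $i \neq j$.

Put $e_i = (b-a)p_i$. For $i \geq 1$, goodness says that $\|e_ix\xi\| \leq \eta\|p_ix\|_2$ for all $x \in N^\Uc$. We have
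$$(b-a)W\xi = \lambda_0bp_0Y\xi + \sum_{i \geq 1} \lambda_ie_i(Y - Y_i)\xi + \sum_{i \geq 1} \lambda_ie_iY_i\xi.$$
The first term has norm at most $\|p_0\|_2 \leq \eta$.

Since $\psi$ is $Z$-central, $R_t(y\xi) = yt\xi$ defines a representation of $Z$ on $H$ which commutes with $A$. Fix $\kappa > 0$ and let $s_i = (t_i + \kappa)^{1/2}$. The second term is $\sum R_{s_i}\zeta_i$, where $\zeta_i = \lambda_ie_is_i^{-1}(Y - Y_i)\xi$. As $\sum s_i^2 \leq 1 + m\kappa$, its squared norm is at most
$$(1 + m\kappa)\sum\|\zeta_i\|^2 \leq (1 + m\kappa)n^2\eta^2\sum\tau(s_i^{-2}t_i^2) \leq (1 + m\kappa)n^2\eta^2,$$
by (\ref{DIFF}). Letting $\kappa \to 0$, the second term has norm at most $n\eta$.

Finally, expand the expected squared norm of the third term. The diagonal terms contribute at most $\eta^2\sum\|p_iY_i\|_2^2 \leq \eta^2$. If $i \neq j$, then $Y_i$ does not involve $\lambda_i$, $Y_j$ does not involve $\lambda_j$, and $Y_{ij}$ involves neither. Hence
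$$\Eb\,\lambda_i\bar\lambda_j\langle e_iY_i\xi, e_jY_j\xi\rangle
= \Eb\,\lambda_i\bar\lambda_j\langle e_i(Y_i - Y_{ij})\xi, e_j(Y_j - Y_{ij})\xi\rangle,$$
which by (\ref{DIFF}) is at most $n^2\eta^2\tau(t_it_j)$ in absolute value. Since $\sum_{i,j}\tau(t_it_j) \leq 1$, the third term has expected norm at most $(n+1)\eta$.
\end{proof}

We can now carry out one step of the construction. It excises a finite set of operators, in trace norm, at an arbitrarily small cost in oscillation.

\begin{lemma}\label{STEP}
Let $N$ be of type ${\rm II}_1$, let $F \subseteq N$ be finite, and let $L \geq 2$ and $\epsilon > 0$. Then there is a partition $q_1, \ldots, q_L$ with $E_Z(q_j) = 1/L$ for all $j$, such that $\sum \osc(q_j) > \osc(1) - 15\epsilon$ and
$$\Big\|\sum_j q_j(x - E_Z(x))q_j\Big\|_2 < L^{-1/2}\|x\|_2 + \epsilon \qquad (x \in F).$$
\end{lemma}

\begin{proof}
We may assume $\epsilon < 1$. We first make some choices in the ${\rm II}_1$ factor $L(\Zb) * \Cb^L$. Let ${\bf u}$ be its canonical Haar unitary, let ${\bf r}_1, \ldots, {\bf r}_L$ be the minimal projections of $\Cb^L$, each of trace $1/L$, and let ${\bf q}_1, \ldots, {\bf q}_L$ be the spectral projections of ${\bf u}$ for $L$ equal arcs. Choose a unitary ${\bf w}$ with ${\bf w}{\bf r}_j{\bf w}^* = {\bf q}_j$ for all $j$, and a polynomial ${\bf P}$ in ${\bf u}$, ${\bf u}^*$, and the ${\bf r}_j$ with $\|{\bf w} - {\bf P}\|_2 < \epsilon$. Fix $k$ larger than the degree of ${\bf P}$ and put
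$${\bf w}_\pm = {\bf u}^{\pm k}{\bf w}, \qquad {\bf P}_\pm = {\bf u}^{\pm k}{\bf P}.$$
Both unitaries ${\bf w}_\pm$ carry ${\bf r}_j$ to ${\bf q}_j$. The leftmost letter of ${\bf P}_\pm$ cannot be cancelled, so ${\bf P}_\pm$ is a linear combination of reduced words which begin with ${\bf u}^{\pm 1}$ and have coefficients in the unit ball of $\Cb^L$. Let $S$ be the sum of $|c|(2n+2)$ over all terms in these two combinations, where $c$ is the scalar multiplying a word and $n$ is its length. Choose $0 < \eta < \epsilon$ with $S\eta < \epsilon$.

Now take masas $D$ and $D'$ of $N$ with $\psi_D(b) - \psi_{D'}(b) > \osc(1) - \epsilon$, and let $\Pc \subseteq D$ satisfy (\ref{FINE}) for $y = b$. By Lemma \ref{GOOD} there are orthogonal $\eta$-good projections $p_1, \ldots, p_m$, each lying below a member of $\Pc$, such that $p_0 = 1 - \sum_{i \geq 1} p_i$ has trace at most $\eta^2$. Split every projection $pp_i$, for $p \in \Pc$ and $i \geq 0$, into $L$ equivalent parts, and let $r_j$ be the sum of the $j$th parts. Then $E_Z(r_j) = 1/L$. Let $D_+$ be a masa of $N$ which contains $\Pc$, the $p_i$, and the $r_j$, and let $\xi$ be the cyclic vector of $\psi_{D_+}$. With $a = \sum a_ip_i$ as in Lemma \ref{RAND}, goodness gives
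\begin{equation}\label{VAL}
|\phi(a) - \psi_D(b)| \leq |\phi(a) - \psi_{D_+}(b)| + \epsilon \leq \eta + \eta^2 + \epsilon < 3\epsilon.
\end{equation}
Also $\|E_N(a)\|_2 \leq 2$, because the terms $E_N(a_i)p_i$ are orthogonal in $L^2(N)$ and $\|E_N(a_i)p_i\|_2 \leq \|a_ip_i\xi\| \leq (1+\eta)\|p_i\|_2$. Starting from $D'$, construct $p_i'$, $r_j'$, $D_-$, $\xi'$, and $a'$ in the same way.

Let $B$ contain $F$ and all the projections $p_i$, $r_j$, $p_i'$, $r_j'$, and let $v \in N^\Uc$ be free from $B$. With independent random phases, put
$$z = \sum\lambda_ip_i, \qquad z' = \sum\lambda_i'p_i', \qquad u = zvz'.$$
Then $u$ is free from $B$ for every value of the phases. So there are two trace-preserving embeddings of $L(\Zb) * \Cb^L$ into $N^\Uc$ which take ${\bf u}$ to $u$, the first taking ${\bf r}_j$ to $r_j$ and the second taking ${\bf r}_j$ to $r_j'$. Both take ${\bf q}_j$ to the same spectral projection $\tilde{q}_j$ of $u$. Let $w_+$ and $P_+$ be the images of ${\bf w}_+$ and ${\bf P}_+$ under the first embedding, and let $w_-$ and $P_-$ be the images of ${\bf w}_-$ and ${\bf P}_-$ under the second.

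Apply Lemma \ref{RAND} to $u = z(vz')$ with $z'$ held fixed, and to $u^* = z'^*(v^*z^*)$ with $z$ held fixed. The expected value of $\|(b-a)P_+\xi\| + \|(b-a')P_-\xi'\|$ is at most $S\eta$, so we can fix the phases to make this sum less than $\epsilon$. Since $w_+$ is unitary, $\langle aw_+\xi, w_+\xi\rangle = \tau(w_+^*E_N(a)w_+) = \phi(a)$. Therefore
\begin{align*}
|\langle bw_+\xi, w_+\xi\rangle - \phi(a)|
&\leq \|w_+ - P_+\|_2 + \|(b-a)P_+\xi\| + |\tau(w_+^*E_N(a)(P_+ - w_+))|\\
&< 4\epsilon.
\end{align*}
The same estimate holds for $w_-$, $\xi'$, and $a'$. Together with (\ref{VAL}) this gives
\begin{equation}\label{GAP}
\langle bw_+\xi, w_+\xi\rangle - \langle bw_-\xi', w_-\xi'\rangle > \osc(1) - 15\epsilon.
\end{equation}
Also, for $x \in F$ and $x^\circ = x - E_Z(x)$, freeness gives $\|\sum \tilde{q}_jx^\circ\tilde{q}_j\|_2^2 = \|x^\circ\|_2^2/L$.

It remains to return to $N$. Represent $w_\pm$ by sequences of unitaries $w_{\pm,n} \in N$, and set $q_{j,n} = w_{+,n}r_jw_{+,n}^*$. The partitions $(q_{j,n})_j$ and $(w_{-,n}r_j'w_{-,n}^*)_j$ both represent $(\tilde{q}_j)$, and all of their members have center-valued trace $1/L$. So after multiplying $w_{-,n}$ by unitaries which tend to $1$ in trace norm along $\Uc$, we may assume the two partitions are equal. Then both masas $w_{\pm,n}D_\pm w_{\pm,n}^*$ contain $(q_{j,n})_j$. Their central states take the values $\psi_{D_\pm}(w_{\pm,n}^*bw_{\pm,n})$ at $b$, and these converge along $\Uc$ to the two terms in (\ref{GAP}). By (\ref{ADD}), the partition $(q_{j,n})_j$ has the required properties for $\Uc$-almost all $n$.
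\end{proof}

When the predual is separable, countably many steps are enough.

\begin{theo}\label{TH}
Let $M$ be a von Neumann algebra with separable predual which has a faithful normal almost periodic state. Then every tight inclusion $M \subseteq A$ admits a conditional expectation. In particular, $M$ is perfect.
\end{theo}

\begin{proof}
By Lemma \ref{EXP} it suffices to show that $\osc(1) = 0$. Let $e \in Z$ be the projection such that $Ne$ is of type I and $N(1-e)$ is of type ${\rm II}_1$. Every masa of $N$ contains $e$, so $\osc(1) = \osc(e) + \osc(1-e)$. The algebra $Ne$ is generated by an increasing sequence of finite-dimensional subalgebras. Averaging over their unitary groups and taking a cluster point, we obtain a state on $eAe$ which extends the normalization of $\phi|_{eMe}$ and is $Ne$-central. This is the central state of every masa of $Ne$, so $\osc(e) = 0$. Passing to the other corner, we may assume $N$ is of type ${\rm II}_1$.

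Suppose $\osc(1) > \delta > 0$, and let $(x_k)$ be dense in $N$ in trace norm. We construct successively finer partitions $\Qc_n$, beginning with $\Qc_0 = \{1\}$, such that for all $n \geq 1$
\begin{enumerate}
\item $\sum_{q \in \Qc_n} \osc(q) > \delta$
\item for $k \leq n$, the element $\sum_{q \in \Qc_n} qx_kq$ is within $1/n$, in trace norm, of the algebra generated by $Z$ and $\Qc_n$.
\end{enumerate}
To obtain $\Qc_n$, apply Lemma \ref{STEP} in the corner determined by each $q \in \Qc_{n-1}$, with $F = \{qx_kq: k \leq n\}$, $L$ large, and $\epsilon$ small. The centralizer of this corner is $qNq$, which is of type ${\rm II}_1$ with center $Zq$.

Let $D$ be the abelian von Neumann algebra generated by $Z$ and all the $\Qc_n$. If $x \in D' \cap N$, then $x = \sum_{q \in \Qc_n} qxq$ for all $n$. So the distance from $x$ to $D$ in trace norm is at most $\|x - x_k\|_2 + 1/n$ whenever $k \leq n$, and hence $x \in D$. Thus $D$ is a masa of $N$.

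By (\ref{ADD}) and the first condition, there are states $\psi_n, \psi_n' \in \Omega$ which are central for $Z \cup \Qc_n$ and satisfy $\psi_n(b) - \psi_n'(b) > \delta$. A cluster point of the sequence $(\psi_n, \psi_n')$ is a pair of distinct $D$-central states in $\Omega$. This contradicts the uniqueness of $\psi_D$.
\end{proof}

A semifinite algebra with separable predual always has a faithful normal almost periodic state: take a density of the form $\sum c_ne_n$ with respect to a trace, where the $e_n$ are projections of finite trace with sum $1$. By results of Connes \cite{C1, C2}, so does every factor of type ${\rm III}_\lambda$, $0 \leq \lambda < 1$, with separable predual. Hence all of these algebras are perfect.

In a larger algebra countably many steps need not produce a masa. We can then continue transfinitely, as in \cite{AW}.

\begin{theo}\label{CH}
Assume the continuum hypothesis, and let $M$ be a ${\rm II}_1$ factor of cardinality $2^{\aleph_0}$. Then every tight inclusion $M \subseteq A$ admits a conditional expectation. In particular, $M$ is perfect.
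\end{theo}

\begin{proof}
Take $\phi = \tau$, so that $N = M$; none of the lemmas used separability of the predual. Suppose $\osc(1) > \delta > 0$. Call a projection $q$ {\it rough} if $\osc(q) > \delta\tau(q)$, and let $\tau_q$ be the state $\tau(q\,\cdot\,q)/\tau(q)$. Let $K$ be the weak* closure of the set of states $\tau_q$ with $q$ rough. By compactness, every state in $K$ has two extensions to $A$ whose values at $b$ differ by at least $\delta$. We will contradict tightness by finding a pure state in $K$.

If $q$ is rough, $F \subseteq M$ is finite, and $\epsilon > 0$, then there is a rough $q' \leq q$ such that $\tau(q') < \epsilon$ and
\begin{equation}\label{EXC}
\|q'(x - \tau_q(x))q'\|_2 < \epsilon\|q'\|_2 \qquad (x \in F).
\end{equation}
To see this, put $\gamma = \osc(q) - \delta\tau(q)$. Lemma \ref{STEP} splits $q$ into arbitrarily small projections $q_j$ such that $\sum(\osc(q_j) - \delta\tau(q_j)) > \gamma/2$ and $\sum_{x \in F}\sum_j \|q_j(x - \tau_q(x))q_j\|_2^2$ is as small as we please. The rough $q_j$ have total trace at least $\gamma/4$, so one of them satisfies (\ref{EXC}). Note that (\ref{EXC}) implies $|\tau_{q'}(x) - \tau_q(x)| < \epsilon$.

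Enumerate the self-adjoint elements of $M$ as $(x_\alpha)$, $\alpha < \aleph_1$. We construct an increasing transfinite sequence of countable sets of projections $S_\alpha$. Writing $\Phi_\alpha$ for the face of states which equal $1$ on $S_\alpha$, we require that
\begin{enumerate}
\item $\Phi_\alpha \cap K \neq \emptyset$
\item all states in $\Phi_{\alpha+1}$ agree at $x_\alpha$.
\end{enumerate}
Start with $S_0 = \emptyset$ and take unions at limit ordinals, where the first condition persists by compactness.

Given $S_\alpha$, choose $f \in \Phi_\alpha \cap K$ and put $x = x_\alpha - f(x_\alpha)$. By the definition of $K$ and (\ref{EXC}), we can choose rough projections $q_n$ such that $\tau_{q_n}(p) \to 1$ for every $p \in S_\alpha$ and
$$\|q_nxq_n\|_2 \leq n^{-2}\|q_n\|_2, \qquad \tau(q_{n+1}) \leq 4^{-n}\tau(q_n).$$
Let $s_n \leq q_n$ be the spectral projection of $q_nxq_n$ for $[-1/n, 1/n]$, so that $\tau(q_n - s_n) \leq n^{-2}\tau(q_n)$. Let $q_n'$ be the largest projection below $s_n$ which is orthogonal to the ranges of $q_m$ and $xq_m$ for all $m > n$. Then $\tau(q_n')/\tau(q_n) \to 1$, the $q_n'$ are orthogonal, and $q_n'xq_m' = 0$ for $n \neq m$. Hence the projections $P_k = \sum_{n \geq k} q_n'$ satisfy $\|P_kxP_k\| \leq 1/k$. Add them to $S_\alpha$ to form $S_{\alpha+1}$. Every state in $\Phi_{\alpha+1}$ vanishes at $x$, and any cluster point of $(\tau_{q_n})$ lies in $\Phi_{\alpha+1} \cap K$.

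The intersection of all the faces $\Phi_\alpha$ meets $K$ and contains only one state, which is therefore pure. This contradiction shows that $\osc(1) = 0$, and Lemma \ref{EXP} completes the proof.
\end{proof}

\begin{coro}
Let $M$ satisfy the hypotheses of Theorem \ref{TH} or Theorem \ref{CH}. If $M$ is a unital C*-subalgebra of a C*-algebra $A$ and separates the pure states of $A$, then $M = A$.
\end{coro}

\begin{proof}
Irreducible representations of $A$ restrict to irreducible representations of $M$ (\cite{D}, 11.1.7). The extensions of a pure state of $M$ form a closed face with only one extreme point. So the inclusion is tight, and there is a conditional expectation $E: A \to M$. For any pure state $f$ on $A$, both $f$ and $f \circ E$ extend the pure state $f|_M$, so they are equal. Thus $E(y) = y$ for all $y \in A$.
\end{proof}

The two theorems use different kinds of pure states. The expectation in Theorem \ref{TH} is obtained using only states of the form $\chi \circ E_D$, the analogs of the diagonalizable states on $\Bc(H)$, which is why no set theory is needed. The state in Theorem \ref{CH}, like the one in \cite{AW}, is assembled in $\aleph_1$ steps and is not attached to any masa by its construction. For general factors of type ${\rm III}_1$ the difficulty lies elsewhere. Lemma \ref{STEP} compares two masas in the centralizer of a single state, and it is almost periodicity which lets us pass, in Lemma \ref{EXP}, from that centralizer to the whole algebra. We do not know how to do without it.

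\bigskip
\begin{thebibliography}{aaaaaaaa}

\bibitem{AAP}
C.\ A.\ Akemann, J.\ Anderson, and G.\ K.\ Pedersen, Diffuse sequences and perfect C*-algebras, {\it Trans.\ Amer.\ Math.\ Soc.\ \bf 298} (1986), 747-762.

\bibitem{AS}
C.\ A.\ Akemann and F.\ W.\ Shultz, Perfect C*-algebras, {\it Mem.\ Amer.\ Math.\ Soc.\ \bf 55} (1985), no.\ 326.

\bibitem{AW}
C.\ Akemann and N.\ Weaver, Not all pure states on $\Bc(H)$ are diagonalizable, arXiv preprint (2006); published as $\Bc(H)$ has a pure state that is not multiplicative on any masa, {\it Proc.\ Nat.\ Acad.\ Sci.\ USA \bf 105} (2008), 5313-5314.

\bibitem{A0}
J.\ Anderson, Pathology in the Calkin algebra, {\it J.\ Operator Theory \bf 2} (1979), 159-167.

\bibitem{A1}
{---------}, Extreme points in sets of positive linear maps on $\Bc(H)$, {\it J.\ Funct.\ Anal.\ \bf 31} (1979), 195-217.

\bibitem{AB}
J.\ Anderson and J.\ W.\ Bunce, Stone-Weierstrass theorems for separable C*-algebras, {\it J.\ Operator Theory \bf 6} (1981), 363-374.

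\bibitem{BHKW}
K.\ Berman, H.\ Halpern, V.\ Kaftal, and G.\ Weiss, Matrix norm inequalities and the relative Dixmier property, {\it Integral Equations Operator Theory \bf 11} (1988), 28-48.

\bibitem{C1}
A.\ Connes, Une classification des facteurs de type III, {\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \bf 6} (1973), 133-252.

\bibitem{C2}
{---------}, Almost periodic states and factors of type ${\rm III}_1$, {\it J.\ Funct.\ Anal.\ \bf 16} (1974), 415-445.

\bibitem{C3}
{---------}, Classification of injective factors, {\it Ann.\ of Math.\ \bf 104} (1976), 73-115.

\bibitem{D}
J.\ Dixmier, {\it C*-Algebras}, North-Holland, 1977.

\bibitem{E}
I.\ Ekeland, On the variational principle, {\it J.\ Math.\ Anal.\ Appl.\ \bf 47} (1974), 324-353.

\bibitem{G}
J.\ Glimm, A Stone-Weierstrass theorem for C*-algebras, {\it Ann.\ of Math.\ \bf 72} (1960), 216-244.

\bibitem{P}
S.\ Popa, Independence properties in subalgebras of ultraproduct ${\rm II}_1$ factors, {\it J.\ Funct.\ Anal.\ \bf 266} (2014), 5818-5846.

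\bibitem{Sa}
S.\ Sakai, On the Stone-Weierstrass theorem of C*-algebras, {\it T\^ohoku Math.\ J.\ \bf 22} (1970), 191-199.

\bibitem{Se}
J.-P.\ Serre, {\it Trees}, Springer, 1980.

\bibitem{Sh}
F.\ W.\ Shultz, Pure states as a dual object for C*-algebras, {\it Comm.\ Math.\ Phys.\ \bf 82} (1982), 497-509.

\bibitem{W}
N.\ Weaver, Set theory and C*-algebras, {\it Bull.\ Symbolic Logic \bf 13} (2007), 1-20.

\end{thebibliography}
\end{document}
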